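# Exceptional theta lifts: bounded length for all real forms, and the pair $D_4\times D_4$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### Previous results

Howe [H] proved that big theta lifts for classical real dual pairs have finite length. Kitagawa [Ki] gave a uniform bound in that setting.

For exceptional groups, the best general result I know is that of Loke and Savin [LS]. They prove finite length for thirteen **split** dual pairs, using the spherical minimal representations of split $E_6,E_7,E_8$. They leave open the fourteenth pair, $D_4\times D_4\subset E_8$. There they expect infinite multiplicities, by analogy with a $p$-adic result of Weissman.

Individual correspondences for other real forms have been computed, for example in [HPS, Lo, GLPS]. Kobayashi [Ko] proved bounded multiplicity for restrictions of minimal representations to symmetric subgroups. This account is from memory, as I could not search the literature.

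### Setting

Let $\mathfrak e$ be a complex simple Lie algebra of exceptional type, and let $Y\subset\mathfrak e\simeq\mathfrak e^*$ be the closure of its minimal nilpotent orbit. We consider the following commuting pairs $(\mathfrak g,\mathfrak g')$.

**(I)** The subalgebra $\mathfrak g\subsetneq\mathfrak e$ belongs to the Deligne–Gross chain [DG]
$$A_1\subset A_2\subset G_2\subset D_4\subset F_4\subset E_6\subset E_7\subset E_8,$$
$\mathfrak g'$ is its centralizer, and $(\mathfrak g,\mathfrak e)\ne(D_4,E_8)$.

**(II)** Take the symmetric subalgebra $\mathfrak{so}_n\oplus\mathfrak z\subset\mathfrak e$, where $(\mathfrak e,n,\mathfrak z)$ is $(E_6,10,\mathbb C)$ or $(E_7,12,\mathfrak{sl}_2)$. Put
$$\mathfrak g=\mathfrak{so}_p,\qquad \mathfrak g'=\mathfrak{so}_q\oplus\mathfrak z,\qquad p+q=n,\quad p>q\ge0 .$$

Let $E$ be a Lie group whose Lie algebra is **any real form** of $\mathfrak e$. Assume that $E$ has finitely many components and that its identity component has finite centre. Nonlinear covers are allowed. Fix a Cartan involution $\theta$, with maximal compact subgroup $K_E$.

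Let $G,G'$ be commuting closed $\theta$-stable subgroups with finitely many components and complexified Lie algebras $\mathfrak g,\mathfrak g'$. Put $K=G\cap K_E$ and $K'=G'\cap K_E$, and write
$$\mathfrak e=\mathfrak k_E\oplus\mathfrak p_E,\qquad \mathfrak g=\mathfrak k\oplus\mathfrak p,\qquad \mathfrak g'=\mathfrak k'\oplus\mathfrak p'.$$
We also allow $E,G,G'$ to be the complex groups regarded as real groups. In that case each of $\mathfrak e,\mathfrak g,\mathfrak g',Y$ is replaced by a product of two copies.

Call an $(\mathfrak e,K_E)$-module $\Omega$ *small* if it has finite length and the zero set of $\operatorname{gr}\operatorname{Ann}\Omega$ lies in $Y$. Every minimal representation is small. For an irreducible $(\mathfrak g',K')$-module $\pi$, define the $(\mathfrak g,K)$-modules
$$\Theta_j(\pi)=H_j(\mathfrak g',K';\Omega\otimes\pi^\vee).$$
The big theta lift is $\Theta(\pi)=\Theta_0(\pi)$.

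### New results

**Theorem A.** *For every real form of a pair in (I) or (II), and every small $\Omega$, there is a constant $N$ such that*
$$\operatorname{length}\Theta_j(\pi)\le N$$
*for all irreducible $\pi$ and all $j\geq 0$. The same holds with $G$ and $G'$ interchanged.*

Family (I) contains the thirteen pairs of [LS]. Theorem A strengthens their theorem in four ways:

- The bound is independent of $\pi$.
- It covers all real forms and all small modules, with no sphericity or unitarity assumption.
- It covers all derived lifts.
- It covers further pairs, including pairs in $G_2$ and $F_4$, and $B_3\times B_2A_1$ and $B_4\times A_1A_1$ in $E_7$.

**Theorem B.** *Let $\Omega$ be the spherical minimal module of split $E_8$, and let $G\simeq G'\simeq\mathrm{Spin}(4,4)$ be the split pair $D_4\times D_4$. For **every** irreducible $(\mathfrak g',K')$-module $\pi$ there is an isomorphism $\iota:(G,K)\to(G',K')$, depending only on the central character of $\pi$, such that*
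$$\dim\operatorname{Hom}_{(\mathfrak g\oplus\mathfrak g',K\times K')}\big(\Omega,\ \iota^*\pi^\vee\boxtimes\pi\big)=\infty .$$
*Hence every big theta lift for this pair has infinite length.*

This proves the expectation of [LS], and does so for every $\pi$. The finite-length question is thus settled for all fourteen split pairs.

The main new tool is an inequality for Casimir operators on the minimal orbit (Lemma 2). It replaces the branching rules, matrix-coefficient estimates and tables of infinitesimal characters used in [LS]. The passage through compact-type lifts follows [LS]. I also use the minimal-vector method of Kempf and Ness [KN] and, for Theorem B, the doubling integral of Piatetski-Shapiro and Rallis [GPSR]. The uniformity in Theorem A, but not the finiteness, uses a general theorem of Kitagawa stated in §5.

## 2. An inequality on the minimal orbit

In §§2–3, $\mathfrak e$ is simple. Normalize its invariant form $(\ ,\ )$ so that long roots have squared length $2$. Let $a\mapsto a^*$ be the antilinear map equal to $-1$ on a compact real form. Then $\langle a,b\rangle=(a,b^*)$ is a positive definite Hermitian form, and the adjoint of $\operatorname{ad}a$ is $\operatorname{ad}a^*$. Call $a$ *Hermitian* if $a^*=a$. Write $x_V$ for the orthogonal projection of $x$ to a nondegenerate subspace $V$.

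The compact adjoint group is transitive on the unit vectors of $Y$. So each unit vector $x\in Y$ gives a long-root $\mathfrak{sl}_2$-triple $x,\ h=[x,x^*],\ x^*$. Denote its span by $\mathfrak s_x$. The eigenspaces of $\operatorname{ad}h$ give the Heisenberg grading
$$\mathfrak e=\bigoplus_{k=-2}^2\mathfrak e(k),\qquad \mathfrak e(2)=\mathbb Cx,\qquad \mathfrak e(-2)=\mathbb Cx^*.$$
Put $\delta=\frac14\dim\mathfrak e(1)$. Thus
$$\delta=1,\ \tfrac72,\ 5,\ 8,\ 14\qquad\text{for}\qquad G_2,\ F_4,\ E_6,\ E_7,\ E_8.$$

For a subalgebra $\mathfrak a$ on which $(\ ,\ )$ is nondegenerate, choose an orthonormal basis $a_i$ and let $C_{\mathfrak a}=\sum(\operatorname{ad}a_i)^2$ be its Casimir operator on $\mathfrak e$. If $\mathfrak a$ is $*$-stable, we take the $a_i$ Hermitian, so that $C_{\mathfrak a}$ is self-adjoint.

**Lemma 1.** *For $x\in Y$, we have $(C_{\mathfrak a}x,x)+2(x_{\mathfrak a},x_{\mathfrak a})=0$.*

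*Proof.* The grading shows that $[x,[x,a]]=-2(x,a)x$ for all $a\in\mathfrak e$. Hence
$$(C_{\mathfrak a}x,x)=-\sum([x,a_i],[x,a_i])=\sum(a_i,[x,[x,a_i]])=-2\sum(x,a_i)^2.\qquad\square$$

**Lemma 2.** *Let $\mathfrak l$ be a $*$-stable subalgebra, and let $x\in Y$ be a unit vector with $\mathfrak s_x\perp\mathfrak l$. Then $\langle C_{\mathfrak l}x,x\rangle\le\delta$.*

*Proof.* The number $\langle C_{\mathfrak l}x,x\rangle=\sum\|[x,a_i]\|^2$ is the squared Hilbert–Schmidt norm of $T=\operatorname{ad}x|_{\mathfrak l}$. We bound the operator norm and the rank of $T$.

Let $a\in\mathfrak l$. Since $a\perp\mathfrak s_x$, its graded decomposition is $a=a_{-1}+a_0+a_1$, and $[a_0,x]=(a_0,h)x=0$. Thus $Ta=[x,a_{-1}]$. As $[x^*,[x,a_{-1}]]=a_{-1}$, we get $\|Ta\|=\|a_{-1}\|$.

Since $[a,a^*]\in\mathfrak l$ is orthogonal to $h$,
$$\|a_1\|^2-\|a_{-1}\|^2=\langle[h,a],a\rangle=(h,[a,a^*])=0 .$$
Therefore $\|Ta\|^2\le\frac12\|a\|^2$.

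For $a,b\in\mathfrak l$ we also have $(x,[a_{-1},b_{-1}])=(x,[a,b])=0$. So the components $a_{-1}$ form an isotropic subspace for the symplectic form $(x,[\cdot,\cdot])$ on $\mathfrak e(-1)$. Hence $\operatorname{rank}T\le2\delta$. The squared Hilbert–Schmidt norm is therefore at most $\frac12\cdot2\delta$. $\square$

**Proposition 3.** *Let $\mathfrak g,\mathfrak g'$ be commuting, mutually orthogonal, $*$-stable subalgebras. Put $\mathfrak l=\mathfrak g\oplus\mathfrak g'$ and $\mathfrak m=\mathfrak l^\perp$. Assume:*

*(a) There are quadratic forms $Q$ on $\mathfrak g$ and $Q'$ on $\mathfrak g'$, positive definite on Hermitian elements, such that $Q(x_{\mathfrak g})=Q'(x_{\mathfrak g'})$ for all $x\in Y$.*

*(b) Every eigenvalue of $C_{\mathfrak l}$ on $\mathfrak m$ is greater than $\delta$.*

*Then*
$$x\in Y,\quad x\perp\mathfrak g,\quad [x,x^*]\perp\mathfrak g'\quad\Longrightarrow\quad x=0. \tag{$\star$}$$
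*The same holds with $\mathfrak g$ and $\mathfrak g'$ interchanged.*

*Proof.* Suppose a unit vector $x$ satisfies the conditions on the left of $(\star)$. The quadratic form $y\mapsto Q(y_{\mathfrak g})-Q'(y_{\mathfrak g'})$ vanishes on the nilpotent cone of $\mathfrak s_x$, since that cone lies in $Y$. Its restriction to $\mathfrak s_x$ is therefore a multiple of $(y,y)$.

The Hermitian elements $h$, $u=x+x^*$ and $v=i(x-x^*)$ all have squared length $2$, so this form takes the same value on all three. By assumption $h_{\mathfrak g'}=u_{\mathfrak g}=v_{\mathfrak g}=0$. Thus
$$Q(h_{\mathfrak g})=-Q'(u_{\mathfrak g'})=-Q'(v_{\mathfrak g'}).$$
Positivity forces $h_{\mathfrak g}=u_{\mathfrak g'}=v_{\mathfrak g'}=0$, so $\mathfrak s_x\subset\mathfrak m$. Now (b) gives $\langle C_{\mathfrak l}x,x\rangle>\delta$, contradicting Lemma 2.

The last assertion holds because the hypotheses are symmetric. $\square$

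## 3. Checking the hypotheses

**Proposition 4.** *Every pair in (I) or (II) satisfies (a) and (b), for any $*$ preserving both members.*

*Proof.* The two members are orthogonal, because they commute and $\mathfrak g$ is semisimple. For $x\in Y$, write $N_V=(x_V,x_V)$.

The Casimir of a simple subalgebra acts on the module of highest weight $\lambda$ by $(\lambda,\lambda+2\rho)$, computed in that subalgebra's own normalization and divided by its Dynkin index. The Casimir of a torus acts by the squared length of the weight.

**Family (I).** All members of the chain have Dynkin index one. By the standard decompositions of the adjoint representations, $C_{\mathfrak g}$ acts by a scalar $d$ on $\mathfrak g$, by zero on $\mathfrak g'$, and by a scalar $c$ on $\mathfrak m$:

| $\mathfrak g$ | $A_1$ | $A_2$ | $G_2$ | $D_4$ | $F_4$ | $E_6$ |
|---|---|---|---|---|---|---|
| constituents of $\mathfrak m$ | $2$ | $3,\bar3$ | $7$ | $8_v,8_s,8_c$ | $26$ | $27,\overline{27}$ |
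| $d$ | 4 | 6 | 8 | 12 | 18 | 24 |
| $c$ | 3/2 | 8/3 | 4 | 7 | 12 | 52/3 |

The case $\mathfrak g=E_7$ is the pair $A_1\times E_7$ reversed, so we omit it.

Lemma 1 and $(x,x)=0$ give
$$(d+2)N_{\mathfrak g}+cN_{\mathfrak m}=0,\qquad N_{\mathfrak g}+N_{\mathfrak g'}+N_{\mathfrak m}=0.$$
Hence $(d+2-c)N_{\mathfrak g}=cN_{\mathfrak g'}$. Both coefficients are positive, which proves (a).

The operator $C_{\mathfrak l}=C_{\mathfrak g}+C_{\mathfrak g'}$ is also scalar on $\mathfrak m$. Each entry of the next table gives $\mathfrak g'$, then its constituent in $\mathfrak m$ up to diagram automorphisms, then this scalar in bold. Bracketed superscripts are Dynkin indices.

| $\mathfrak g\backslash\mathfrak e$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|
| $A_1$ | $A_1^{[3]},4$: **4** | $C_3,\Lambda^3_0$: **9** | $A_5,20$: **12** | $D_6,32$: **18** | $E_7,56$: **30** |
| $A_2$ | $0$: **8/3** | $A_2^{[2]},6$: **6** | $A_2^2,3\otimes3$: **8** | $A_5,15$: **12** | $E_6,27$: **20** |
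| $G_2$ | | $A_1^{[8]},5$: **11/2** | $A_2^{[2]},8$: **7** | $C_3,\Lambda^2_0$: **10** | $F_4,26$: **16** |
| $D_4$ | | $0$: **7** | $T_2$: **8** | $A_1^3,2\otimes2\otimes1$: **10** | $D_4,8$: **14** |
| $F_4$ | | | $0$: **12** | $A_1^{[3]},3$: **40/3** | $G_2,7$: **16** |
| $E_6$ | | | | $T_1$: **18** | $A_2,3$: **20** |
| $\delta$ | 1 | 7/2 | 5 | 8 | 14 |

Every scalar exceeds $\delta$, except for the excluded pair $D_4\times D_4$, where equality holds. This proves (b).

**Family (II).** Write
$$\mathfrak e=\mathfrak{so}_p\oplus\mathfrak{so}_q\oplus V\oplus\mathfrak z\oplus S,\qquad V=\mathbb C^p\otimes\mathbb C^q,$$
where $S=16\oplus\overline{16}$ for $E_6$ and $S=32\otimes2$ for $E_7$. The Casimir of $\mathfrak{so}_r$ acts by $2(r-2)$ on $\mathfrak{so}_r$, by $r-1$ on $\mathbb C^r$, and by $r(r-1)/8$ on spinors. The Casimir of $\mathfrak z$ acts on $S$ by $c_{\mathfrak z}=3/4$ for $E_6$ and $c_{\mathfrak z}=3/2$ for $E_7$.

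Applying Lemma 1 to $\mathfrak{so}_p$, $\mathfrak{so}_n$ and $\mathfrak z$ gives
$$2N_{\mathfrak{so}_p}+N_V+\tfrac p8N_S=0,\qquad 2(N_{\mathfrak{so}_p}+N_{\mathfrak{so}_q}+N_V)+\tfrac n8N_S=0,\qquad N_S=-\kappa N_{\mathfrak z},$$
with $\kappa=8/3$ for $E_6$ and $\kappa=4$ for $E_7$. Therefore
$$N_{\mathfrak{so}_p}=N_{\mathfrak{so}_q}+\tfrac{\kappa(p-q)}{16}N_{\mathfrak z}.$$
The algebraic ideals $\mathfrak{so}_q$ and $\mathfrak z$ of $\mathfrak g'$ are $*$-stable, and $p>q$. So (a) holds.

On $V$, the operator $C_{\mathfrak l}$ acts by $n-2$, which is $8>5$ or $10>8$. On $S$ it acts by
$$\frac{p(p-1)+q(q-1)}8+c_{\mathfrak z}\ \ge\ \frac{n^2-2n}{16}+c_{\mathfrak z}.$$
The right side is $23/4>5$ or $9>8$. So (b) holds. $\square$

## 4. Finite length

We return to the setting of Theorem A and take $a^*=-\theta(\bar a)$, where the bar is conjugation for the real form. Then $(\star)$ holds in both directions. For a complex group regarded as a real group, apply Proposition 3 to each of the two simple factors. Only $(\star)$ and its reverse are used below, so it suffices to treat one direction of lifting.

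We may assume that $E,G,G'$ are connected. Indeed, $\pi$ restricts to a sum of at most $[K':K'^\circ]$ irreducible $(\mathfrak g',K'^\circ)$-modules. Homology relative to $K'$ is a direct summand of homology relative to $K'^\circ$. Finally, $(\mathfrak g,K)$-length is at most $\mathfrak g$-length.

We use Hilbert's finiteness theorem in the following form. If a reductive group $\Gamma$ acts linearly on $V$, then $S(V)^\Gamma$ is a finitely generated algebra. Moreover, the invariants of a finitely generated equivariant $S(V)$-module are finitely generated over $S(V)^\Gamma$.

**Lemma 5.** *Let either $V=\mathfrak e$, with $\Gamma\subset\operatorname{Int}(\mathfrak e)$ the connected subgroup with Lie algebra $\mathfrak g'$, or $V=\mathfrak p_E$, with $\Gamma=K'_{\mathbb C}$. Let $M$ be a finitely generated graded $\Gamma$-equivariant $S(V)$-module supported on $Y\cap V$. Then $M^\Gamma$ is finitely generated over $S(V\cap\mathfrak g)$.*

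*Proof.* The module $\overline M=M/(V\cap\mathfrak g)M$ is supported on the closed $\Gamma$-stable cone $Y_0=Y\cap V\cap\mathfrak g^\perp$.

Given $y\in Y_0$, choose $x$ of minimal norm in the closure of $\Gamma y$. For Hermitian $a\in\operatorname{Lie}\Gamma$,
$$0=\frac d{dt}\Big|_{t=0}\|e^{t\operatorname{ad}a}x\|^2=2(a,[x,x^*]).$$
Thus $[x,x^*]\perp\operatorname{Lie}\Gamma$. In the second case $[x,x^*]$ lies in $\mathfrak k_E$, so it is also orthogonal to $\mathfrak p'$. In both cases, therefore, $[x,x^*]\perp\mathfrak g'$, and $(\star)$ gives $x=0$.

It follows that every homogeneous $\Gamma$-invariant of positive degree vanishes on $Y_0$, and so acts nilpotently on $\overline M$. By Hilbert's theorem, $\overline M^\Gamma$ is finite dimensional. Since $\Gamma$ is reductive and centralizes $\mathfrak g$,
$$\overline M^\Gamma=M^\Gamma/(V\cap\mathfrak g)M^\Gamma.$$
The graded Nakayama lemma finishes the proof. $\square$

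Put $\mathcal A=U(\mathfrak e)/\operatorname{Ann}\Omega$, and let $Z(\cdot)$ denote the centre of an enveloping algebra.

**Proposition 6.**

1. *There is a finite-dimensional $\operatorname{Ad}(G)$-stable subspace $F\subset\mathcal A^{\mathfrak g'}$ with $\mathcal A^{\mathfrak g'}=F\cdot U(\mathfrak g)$.*
2. *The algebra $\mathcal A^{\mathfrak g\oplus\mathfrak g'}$ is a finitely generated module over each of $Z(\mathfrak g)$ and $Z(\mathfrak g')$.*
3. *For every finite-dimensional $K'$-module $\tau$, the module $(\Omega\otimes\tau)^{K'}$ is finitely generated over $U(\mathfrak g)$.*

*Proof.* Taking invariants of a reductive group commutes with taking associated graded modules. Also, lifts of homogeneous generators of an associated graded module generate the filtered module, by induction on degree.

By Lemma 5, $(\operatorname{gr}\mathcal A)^{\mathfrak g'}$ is finitely generated over $S(\mathfrak g)$. This gives (1), with $F$ a sufficiently large piece of the filtration.

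By Hilbert's theorem, $(\operatorname{gr}\mathcal A)^{\mathfrak g\oplus\mathfrak g'}$ is then finitely generated over $S(\mathfrak g)^{\mathfrak g}=\operatorname{gr}Z(\mathfrak g)$. Together with the symmetric statement, this gives (2).

For (3), choose a good $K_E$-stable filtration of $\Omega$. Then $\operatorname{gr}\Omega$ is a finitely generated $S(\mathfrak p_E)$-module supported on $Y\cap\mathfrak p_E$. Apply Lemma 5 to $\operatorname{gr}\Omega\otimes\tau$. $\square$

**Proposition 7.** *Every $\Theta_j(\pi)$ has finite length.*

*Proof.* Since $U(\mathfrak g')$ is Noetherian, $\pi^\vee$ has a projective resolution by $(\mathfrak g',K')$-modules $U(\mathfrak g')\otimes_{U(\mathfrak k')}\tau_j$ with $\dim\tau_j<\infty$. So $\Theta_j(\pi)$ is the homology of a complex of $(\mathfrak g,K)$-modules with terms $(\Omega\otimes\tau_j)^{K'}$. By Proposition 6(3) and the Noetherian property, it is finitely generated over $U(\mathfrak g)$.

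The algebra $\mathcal A^{\mathfrak g'}$ acts on $\Theta_j(\pi)$ through its action on $\Omega$. By Wigner's lemma, $Z(\mathfrak g')$ acts there by the infinitesimal character of $\pi$. By Proposition 6(2), the image of $\mathcal A^{\mathfrak g\oplus\mathfrak g'}$ in $\operatorname{End}\Theta_j(\pi)$ is finite dimensional. In particular, an ideal of finite codimension in $Z(\mathfrak g)$ kills $\Theta_j(\pi)$.

A finitely generated $(\mathfrak g,K)$-module with this property is admissible and has finite length [W, Theorems 3.4.1 and 4.2.1]. $\square$

## 5. The uniform bound

We use two published results, for connected groups as above.

**(K1)** (Kitagawa [Ki, §7].) There is a constant $N_1$ such that the $U(\mathfrak e)^{\mathfrak g'}$-module $H_j(\mathfrak g',K';V\otimes V')$ has length at most $N_1$, for all $j$, all irreducible $(\mathfrak e,K_E)$-modules $V$, and all irreducible $(\mathfrak g',K')$-modules $V'$.

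**(K2)** ([KO, §4]; also [Ki].) Let $P\subset G$ be a minimal parabolic subgroup. There is a constant $N_2$ bounding the lengths of all principal series $\operatorname{Ind}_P^G\sigma$, where $\sigma$ is an irreducible finite-dimensional representation of the Levi quotient of $P$.

Statement (K1) holds for general reductive subgroups and does not by itself control length over $\mathfrak g$. Proposition 6(1) supplies that control.

*Proof of Theorem A.* Let $F$ be as in Proposition 6(1). We first show that every irreducible $(\mathfrak g,K)$-module $L$ satisfies
$$\operatorname{length}(F\otimes L)\le N_2(\dim F)^2. \tag{1}$$
By Casselman's subrepresentation theorem, $L$ embeds in some $\operatorname{Ind}_P^G\sigma$. Then $F\otimes L$ embeds in $\operatorname{Ind}_P^G(F\otimes\sigma)$.

Let $\sigma_1$ be a composition factor of the $P$-module $F\otimes\sigma$. On the compact group $P\cap K$, the irreducible representation $\sigma$ occurs in $F^\vee\otimes\sigma_1$. Thus $\dim\sigma_1\ge\dim\sigma/\dim F$. So $F\otimes\sigma$ has at most $(\dim F)^2$ composition factors, and (K2) gives (1).

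By (K1) and the long exact homology sequence, $\Theta_j(\pi)$ has length at most $N_1\operatorname{length}\Omega$ over $U(\mathfrak e)^{\mathfrak g'}$. This algebra acts through its quotient $\mathcal A^{\mathfrak g'}$.

Let $M$ be one of these composition factors. By Proposition 7, it contains an irreducible $(\mathfrak g,K)$-submodule $L$. Since $M$ is simple,
$$M=\mathcal A^{\mathfrak g'}L=F\,U(\mathfrak g)L=FL.$$
So $M$ is a quotient of the $\mathfrak g$-module $F\otimes L$. By (1),
$$\operatorname{length}\Theta_j(\pi)\le N_1N_2(\dim F)^2\operatorname{length}\Omega .$$
The right side is independent of $\pi$ and $j$. $\square$

## 6. The split pair $D_4\times D_4$

Now let $E$ be the split linear group of type $E_8$, and let $\Omega$ be its minimal module, with spherical vector $v_0$. We use the following facts ([BK]; see also [LS, §§3–4]).

- We have $\mathfrak k_E\simeq\mathfrak{so}_{16}$, the module $\mathfrak p_E=V(\omega)$ is a half-spin module, and $\Omega=\bigoplus_{n\ge0}V(n\omega)$ under $K_E$.
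- For the filtration $U_n(\mathfrak e)v_0$, the module $R=\operatorname{gr}\Omega$ is the coordinate ring of the pure-spinor cone $Y\cap\mathfrak p_E$. It is a domain, and $R_n=V(n\omega)$.

We will map $\Omega$ onto a one-parameter family of representations of $\mathrm{Spin}(8,8)$, and then apply the doubling integral to each.

### 6.1. A subgroup adapted to $\pi$

We have
$$\mathfrak e=\mathfrak g\oplus\mathfrak g'\oplus\bigoplus_{i=1}^3V_i\otimes V_i',$$
where the $V_i$ and $V_i'$ are the eight-dimensional irreducible modules. The centre of $G'$ is $\{1,z_1,z_2,z_3\}\simeq(\mathbb Z/2)^2$. Here $z_i$ acts trivially on $V_i'$ and by $-1$ on the other two.

Every character of $(\mathbb Z/2)^2$ is trivial on some non-identity element. So we can choose $z=z_i$ acting trivially on $\pi$. Put
$$\mathfrak h=\mathfrak e^z=\mathfrak g\oplus\mathfrak g'\oplus (V_i\otimes V_i')=\mathfrak{so}(V_i\oplus V_i').$$
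This subalgebra is $\theta$-stable and defined over $\mathbb R$. It is split, because it contains the split rank-eight algebra $\mathfrak g\oplus\mathfrak g'$. Its real standard module is an orthogonal sum $W\oplus W'$ of two spaces of signature $(4,4)$.

We obtain a homomorphism $H=\mathrm{Spin}(8,8)\to E$ identifying $\mathrm{Spin}(W)$ with $G$ and $\mathrm{Spin}(W')$ with $G'$. Under this identification, $z$ generates the kernel of $H\to\mathrm{SO}(8,8)$. The maximal compact subgroup $K_H$ is an almost direct product of two copies of $\mathrm{Spin}(8)$, each containing $z$. The fixed space $\Omega^z$ is an $(\mathfrak h,K_H)$-direct summand of $\Omega$ containing $v_0$.

Let $C\in Z(\mathfrak h)$ be the Casimir element. For $s\in\mathbb C$, put
$$\lambda(s)=8s(s-7),\qquad \Omega_s=\Omega^z/(C-\lambda(s))\Omega^z .$$
Choose coordinates in which the highest weight of the half-spin module $\mathfrak e/\mathfrak h$ is $\omega=(\frac12,\dots,\frac12)$. Let $\chi_s$ be the infinitesimal character of $\mathfrak h$ with parameter
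$$\rho-2s\omega=(7-s,\,6-s,\,\dots,\,-s).$$

**Lemma 8.** *The module $\Omega_s$ has infinitesimal character $\chi_s$, and the image of $v_0$ in it is nonzero. Each irreducible representation $\mu$ of the first factor $\mathrm{Spin}(8)\subset K_H$ occurs in $\Omega_s$ at most $\dim\mu$ times, and only if $\mu(z)=1$.*

*Proof.* **Infinitesimal character.** We have $\chi_s(C)=\lambda(s)$. Negating and reversing the eight coordinates shows that $\chi_s=\chi_{7-s}$. So for each $u\in Z(\mathfrak h)$ there is a polynomial $P_u$ with $\chi_s(u)=P_u(\lambda(s))$ for all $s$. The element $u-P_u(C)$ then kills every $\mathfrak h$-module $V(n\omega)$.

The symmetric subalgebras $\mathfrak h$ and $\mathfrak k_E$, both of type $D_8$, are conjugate under $\operatorname{Int}(\mathfrak e)$. The conjugate of $u-P_u(C)$ in $Z(\mathfrak k_E)$ kills every $K_E$-type of $\Omega$. Since $\operatorname{Ann}\Omega$ is stable under $\operatorname{Int}(\mathfrak e)$, the element $u-P_u(C)$ itself kills $\Omega$. Hence $\Omega_s$ has infinitesimal character $\chi_s$.

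**Nonvanishing.** The symbol of $C$ in $R_2$ is the function $q(x)=(x_{\mathfrak h},x_{\mathfrak h})$. We claim that $q\ne0$.

Take a $\theta$-stable split Cartan subalgebra of $\mathfrak h$, which is also one of $\mathfrak e$. Choose a root $\alpha$ of $\mathfrak e$ that is not a root of $\mathfrak h$, and a corresponding triple $e_\alpha,\ h_\alpha,\ f_\alpha=-\theta e_\alpha$. The element
$$x=h_\alpha+i(e_\alpha+f_\alpha)$$
lies in $\mathfrak p_E$. It is nilpotent in this root $\mathfrak{sl}_2$, so it lies in $Y$. Since $x_{\mathfrak h}=h_\alpha$, we get $q(x)=2$, proving the claim.

As $R$ is a domain, $C-\lambda(s)$ raises the filtration degree of every nonzero vector by exactly two. Therefore $v_0$ is not in its image, and
$$\Omega/(C-\lambda(s))\Omega\simeq R/qR\qquad\text{as }K_H\text{-modules}.$$

**Multiplicities.** The algebra $\mathfrak k_H=\mathfrak k_E^z\simeq\mathfrak{so}_8\oplus\mathfrak{so}_8$ is a symmetric subalgebra of $\mathfrak k_E\simeq\mathfrak{so}_{16}$. It is therefore the stabilizer of an orthogonal decomposition $\mathbb C^8\oplus\mathbb C^8$ of the standard module of $\mathfrak k_E$.

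In the projective spinor variety, the graphs of anti-isometries between the two summands form a dense orbit. The isotropy algebra is a diagonal $\mathfrak{so}_8$. Being semisimple, it kills the corresponding pure spinor. Restriction to the orbit of this spinor embeds each $R_n$ in
$$\mathbb C[(\mathrm{Spin}_8\times\mathrm{Spin}_8)/\Delta\mathrm{Spin}_8]=\bigoplus_\mu\mu\boxtimes\mu^\vee .$$

The generator of the kernel of $\mathrm{Spin}_{16}\to\mathrm{SO}_{16}$ lies in the first $\mathrm{Spin}_8$ and acts on $R_n$ by $(-1)^n$. So a given $\mu\boxtimes\mu^\vee$ occurs in degrees of only one parity. Multiplication by $q$ injects $R_n$ into $R_{n+2}$. Thus $\mu\boxtimes\mu^\vee$ survives in $R/qR$ only in the first degree where it occurs, and it has multiplicity at most one there. Finally, $z$ acts trivially on $\Omega_s$ by definition. $\square$

### 6.2. Degenerate principal series

Choose one of the two connected families of maximal isotropic subspaces of $W\oplus W'$. Let $\Xi\subset\Lambda^8(W\oplus W')$ be the set of nonzero decomposable vectors representing its members. Let $I(s)$ be the $(\mathfrak h,K_H)$-module of $K_H$-finite functions on $\Xi$ satisfying
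$$f(t\xi)=|t|^{-s}f(\xi)\qquad(t\in\mathbb R^\times).$$
This is the spherical degenerate principal series of a Siegel parabolic subgroup. Its contragredient is $I(7-s)$.

For $s=-2m$ with $m\in\mathbb Z_{\ge0}$, the restrictions of homogeneous polynomials of degree $2m$ form a submodule $V(4m\omega')$. Here $\omega'$ is the half-spin weight attached to the chosen family. Choose the family so that $\omega'=\omega$. Since the infinitesimal character of $I(s)$ depends polynomially on $s$, it equals $\chi_s$ for all $s$.

The group $\mathrm{SO}(8)=\mathrm{Spin}(8)/\langle z\rangle$ coming from the first factor of $K_H$ acts simply transitively on $\Xi/\mathbb R^\times$. So each $\mu$ with $\mu(z)=1$ occurs in $I(s)$ exactly $\dim\mu$ times, and $I(s)$ is multiplicity free under $K_H$.

We recall why $I(s)$ is irreducible outside a countable set of $s$. In the compact picture, the spaces $V(4m\omega)$ increase with $m$, contain the spherical vector, and have dense union by Stone–Weierstrass. So any given $K_H$-type lies in the submodule generated by the spherical vector for some $s$. By polynomial dependence, it does so for all but finitely many $s$. Outside a countable set, the spherical vector is thus cyclic in both $I(s)$ and its contragredient, and this forces irreducibility.

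**Proposition 9.** *If $I(s)$ is irreducible, then $\Omega_s\simeq I(s)$.*

*Proof.* By Lemma 8, the submodule of $\Omega_s$ generated by $v_0$ has an irreducible spherical quotient with infinitesimal character $\chi_s$. For a split group, an irreducible spherical module is determined by its infinitesimal character. So $I(s)$ is a subquotient of $\Omega_s$.

This subquotient already attains every multiplicity bound in Lemma 8. It must therefore be all of $\Omega_s$. $\square$

### 6.3. Proof of Theorem B

The Cartan involution gives Euclidean structures on $W$ and $W'$. Choose an anti-isometry $J:W\to W'$ of the indefinite forms that preserves these Euclidean structures. Composing with a reflection if necessary, we may assume its graph belongs to our chosen family. Conjugation by $J$ induces an isomorphism $\iota:(G,K)\to(G',K')$. These choices depend only on $z$.

Put $\overline G=G'/\langle z\rangle=\mathrm{SO}_0(W')$. Let $w_1,\dots,w_8$ be a Euclidean orthonormal basis of $W$. For $g\in\overline G$, put
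$$\xi_g=(w_1+gJw_1)\wedge\dots\wedge(w_8+gJw_8)\in\Xi .$$
The map $g\mapsto[\xi_g]$ is an open embedding of $\overline G$ in $\Xi/\mathbb R^\times$. Writing $\|g\|$ for the operator norm, we have
$$\|\xi_g\|^2=\det(1+g^{\mathsf T}g)\ge\|g\|^2,\qquad (a,b)\,\xi_g=\xi_{bg\iota(a)^{-1}}\quad(a\in G,\ b\in G'). \tag{2}$$

Since $z$ acts trivially on $\pi$, there is a Hilbert globalization $\hat\pi$ of $\pi$ as a representation of $\overline G$. Its operator norm is bounded by a constant times a power of $\|g\|$. Also, $\|g\|^{-r}$ is integrable on $\overline G$ for large $r$. By (2), for all sufficiently large real $s$, the doubling integral
$$Z_s(f)=\int_{\overline G}f(\xi_g)\,\hat\pi(g)\,dg$$
converges for every continuous $f$ with $f(t\xi)=|t|^{-s}f(\xi)$. It is continuous for the norm $\sup_{\|\xi\|=1}|f(\xi)|$, and it satisfies
$$Z_s((a,b)f)=\hat\pi(b)\,Z_s(f)\,\hat\pi(\iota(a))^{-1}.$$

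The function $g\mapsto f(\xi_g)$ can be any element of $C_c^\infty(\overline G)$, so $Z_s\ne0$. By density, $Z_s$ is nonzero on the $K_H$-finite functions. For such $f$, the operator $Z_s(f)$ is $K'$-finite on both sides. By admissibility it belongs to $\pi^\vee\otimes\pi$. Differentiating the equivariance relation gives a nonzero $(\mathfrak g\oplus\mathfrak g',K\times K')$-map
$$I(s)\longrightarrow\iota^*\pi^\vee\boxtimes\pi .$$

By Proposition 9, for every sufficiently large real $s$ outside a countable set, the composite
$$\phi_s:\ \Omega\twoheadrightarrow\Omega^z\twoheadrightarrow\Omega_s\simeq I(s)\longrightarrow\iota^*\pi^\vee\boxtimes\pi$$
is nonzero. It satisfies $\phi_s\circ C=\lambda(s)\phi_s$. The numbers $\lambda(s)$ are distinct for $s>7/2$, so these maps are linearly independent. This proves infinite multiplicity.

Contraction with $\pi^\vee$ turns the $\phi_s$ into infinitely many linearly independent maps from $\Theta(\pi)$ to the irreducible module $\iota^*\pi^\vee$. Hence $\Theta(\pi)$ has infinite length. The same argument applies with $G$ and $G'$ interchanged. $\square$

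**Scope.** The constant in Theorem A is not explicit, and I do not claim that $\Theta(\pi)$ has a unique irreducible quotient. Theorem B concerns only the split form of $D_4\times D_4$.
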